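\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{Normal endomorphisms and unique decompositions of analytic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hauser and M\"uller proved in 1990 that formal and algebraic germs of complex spaces decompose uniquely into indecomposable direct factors. The case of general analytic germs has remained open. We settle it over every complete valued field, and show that every formal product decomposition of an analytic germ is approximated by convergent ones. The proof represents endomorphisms of a germ on its tangent space and lifts suitable idempotents by means of stable manifolds. In characteristic zero the method also gives unique decomposition theorems for map germs, local dynamical systems and group actions, although formal decompositions of such objects need not converge.
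\end{abstract}

\keywords{Analytic germ, direct product, idempotent, stable manifold, Artin approximation, Krull--Schmidt theorem}
\subjclass[2020]{32B10, 13J07, 14B05, 37F80}

\maketitle

\section*{Introduction}
A germ of an analytic space is always a finite product of indecomposable germs, because the embedding dimension is additive. This paper is about the question whether the factors are determined by the germ. The model for a positive answer is the Krull--Schmidt theorem, whose proof rests on the fact that an indecomposable module of finite length has a local endomorphism ring. For germs there are two obstacles: endomorphisms cannot be added, and formal constructions need not converge.

R.~Ephraim proved uniqueness for reduced complex germs, first in the irreducible case \cite{Eph76} and then in general \cite{Eph78}. C.~Horst \cite{Horst} treated Artinian germs in characteristic zero. H.~Hauser and G.~M\"uller \cite[theorems 1--3]{HM} established cancellation for all complex analytic germs, and unique decomposition for formal germs and for germs defined by algebraic power series. They left open unique decomposition for arbitrary analytic germs, and the problem is still recorded as open in \cite[\S 2.3]{HU}. Recently T.~Sakurai \cite{Sakurai} extended Horst's theorem to split finite-dimensional local algebras of any characteristic. The natural way to deduce the analytic statement from the formal one is to show that an indecomposable germ remains indecomposable after completion. However, the equations of the two factors must depend on separate sets of variables, and Artin's approximation theorem fails in general under constraints of this kind (see \cite{Gabrielov} and the survey \cite{Rond}).

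We solve the problem in theorem~\ref{thm:main}: \emph{over any complete valued field, every analytic germ is uniquely a product of indecomposable germs, and every formal decomposition is approximated to any order by convergent ones.} Over $\CC$ the uniqueness is new for germs that are neither reduced nor algebraic. In characteristic zero we go further and prove unique decomposition for all diagrams of finitely many germs (theorem~\ref{thm:diagrams}). This includes map germs up to left-right equivalence and self-maps up to analytic conjugacy. In that generality completion does not preserve indecomposability.

The strategy is taken from homotopy theory. D.~Franeti\v{c} and P.~Pave\v{s}i\'{c} \cite{FP} represent the self-maps of an H-space on its homotopy groups. They show that this representation reflects units and lifts idempotents, and use it to prove that indecomposable finite $p$-local H-spaces are strongly indecomposable, from which uniqueness follows. We replace homotopy groups by the tangent space. A germ $X$ usually has no H-structure, but each product decomposition provides a binary operation $X\times X\to X$, and the proof only needs to know the linear part of that operation. The existence of an operation with a prescribed linear part is an unconstrained problem, to which Artin's theorem does apply. The factors, which in \cite{FP} are mapping telescopes, are then recovered as stable manifolds.

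In \S\ref{sect:normal} we introduce the monoid of normal endomorphisms, our substitute for the endomorphism ring. In \S\ref{sect:unique} we show that its idempotents come from convergent decompositions, and that decompositions into strongly indecomposable factors are unique. In \S\ref{sect:strong} we prove that indecomposability implies strong indecomposability, first for germs and then for diagrams, and give two examples that mark the limits of these results.

Throughout, $k$ is a field that is complete with respect to an absolute value. The trivial absolute value is allowed. Germs need not be reduced.

\section{Germs and normal endomorphisms}\label{sect:normal}

\subsection{Basic properties}
For a power series $h=\sum c_\alpha x^\alpha$ over $k$ and $\rho>0$ put $\|h\|_\rho=\sum|c_\alpha|\rho^{|\alpha|}$. The norm of a tuple is the largest norm of its entries. Since the norm is submultiplicative,
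\begin{equation}\label{eq:subst}
\|h\circ g\|_\rho\le\|h\|_\sigma\quad\text{whenever } g(0)=0\text{ and }\|g\|_\rho\le\sigma .
\end{equation}
The series with finite norm for some $\rho$ form the ring $k\{x\}$. A \emph{germ} $X$ is given by a non-zero algebra $\OO_X=k\{x\}/I$, and a morphism $f\colon X\to Y$ by a $k$-algebra homomorphism $f^*\colon\OO_Y\to\OO_X$.

We use the following standard facts (see \cite[\S I.1]{GLS}). The algebra $\OO_X$ is noetherian and local; its maximal ideal is denoted by $\mm$. Homomorphisms are given by substitution of convergent series. A homomorphism that is surjective on cotangent spaces $\mm/\mm^2$ is surjective, and one can always choose a presentation with $I\subseteq(x)^2$. The product of the germs given by $k\{x\}/I$ and $k\{y\}/J$ is given by $k\{x,y\}/(I,J)$.

The tangent space $TX=(\mm/\mm^2)^*$ takes products to direct sums. It vanishes only for the \emph{trivial} germ, whose algebra is $k$. Germs over $k$ with the trivial absolute value are called \emph{formal}, so all our statements apply to them as well. The completion $X\mapsto\widehat X$ preserves products and tangent spaces.

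Fix a small category $\DD$ with finitely many objects and any set of arrows. A \emph{diagram} is a functor $d\mapsto X_d$ from $\DD$ to germs, and morphisms of diagrams are natural transformations. Products are formed objectwise, and $TX:=\bigoplus_dTX_d$. We describe morphisms between products by formulas in variables, writing $0$ for the constant morphism.

\begin{example}\label{ex:diagrams}
If $\DD$ has only one arrow, a diagram is just a germ. If $\DD=(\bullet\to\bullet)$, diagrams are map germs and isomorphism is left-right equivalence. If $\DD$ is the monoid of non-negative integers, diagrams are self-maps of germs and isomorphism is analytic conjugacy. If $\DD$ is a group, we obtain its actions on germs.
\end{example}

The representation $T\colon\End(X)\to\End_k(TX)$ reflects units. We need this in the following form.

\begin{lemma}\label{lem:units}
Let $f\colon X\to Y$ and $g\colon Y\to X$ be morphisms of diagrams. If $Tf$ and $Tg$ are bijective, then $f$ and $g$ are isomorphisms.
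\end{lemma}
\begin{proof}
At each object, $(gf)^*$ and $(fg)^*$ are surjective endomorphisms of noetherian rings, so they are bijective.
\end{proof}

Morphisms in both directions are necessary, as the inclusion of a double point into a line shows.

\subsection{Normal endomorphisms}
Not every idempotent endomorphism comes from a product. For instance, the node $xy=0$ is indecomposable and retracts onto an axis. The same difficulty arises for groups, and we borrow the term that is used there.

\begin{definition}
Let $X$ be a diagram. An element $a\in\End_k(TX)$ is \emph{normal} if there is a morphism $\mu\colon X\times X\to X$ such that
\[
T\mu(u,v)=au+(1-a)v .
\]
We then say that $\mu$ \emph{realizes} $a$. The set of normal elements is denoted by $N(X)$.
\end{definition}

Note that $a$ is the tangent map of the endomorphism $x\mapsto\mu(x,0)$.

For an endomorphism $a$ of a finite-dimensional vector space, let $a^\omega$ be its \emph{Fitting projection}, that is, the projection onto $\im a^n$ along $\ker a^n$ for large $n$. This construction commutes with transposition, and $ha=bh$ implies $ha^\omega=b^\omega h$. If $a$ is an algebra endomorphism, then so is $a^\omega$, since it projects onto a subalgebra along an ideal.

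\begin{proposition}\label{prop:normal}
Let $X$ be a diagram.
\begin{enumerate}[(i)]
\item If $a,b\in N(X)$, then $1-a$ and $ab$ belong to $N(X)$.
\item If $X=Y\times Z$, then the projection onto $TY$ along $TZ$ is normal.
\item If $j\colon Y\to X$ and $p\colon X\to Y$ satisfy $pj=1$, then $Tp\,N(X)\,Tj\subseteq N(Y)$.
\item If $X$ is formal and $a\in N(X)$, then $a^\omega\in N(X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mu$ and $\nu$ realize $a$ and $b$. Then $\mu(y,x)$ realizes $1-a$ and $\mu(\nu(x,y),y)$ realizes $ab$, which proves (i). For (ii) use $((y,z),(y',z'))\mapsto(y,z')$, and for (iii) use $p\mu(j\times j)$.

For (iv) consider the endomorphism $\Phi(x,y)=(\mu(x,y),y)$ of $X\times X$. The Fitting projections of $\Phi^*$ on the algebras $\OO_{X_d\times X_d}/\mm^q$ are algebra endomorphisms, compatible with the change of $q$ and with the arrows of $\DD$. Since the local rings are complete, they define an endomorphism $\Psi$ of $X\times X$ with $T\Psi=(T\Phi)^\omega$. In the coordinates $(u-v,v)$ we have $T\Phi=a\oplus1$, hence $T\Psi=a^\omega\oplus1$. The first component of $\Psi$ therefore has tangent map $a^\omega(u-v)+v$, so it realizes $a^\omega$.
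\end{proof}

\section{Uniqueness of decompositions}\label{sect:unique}
Our first aim is to lift idempotents of $N(X)$ to decompositions of $X$. The factors are provided by the next lemma. It is a form of the classical strong stable manifold theorem (cf.\ \cite{HPS}). We include a proof because we need it for singular germs and general ground fields, together with a description of the ideal that makes naturality evident.

\begin{lemma}\label{lem:stable}
Let $F$ be an endomorphism of a germ $X$ such that $TX=\ker TF\oplus\im TF$. Put
\[
J_n=(F^n)^*(\mm)\,\OO_X,\qquad J=\bigcap_{n\ge1}J_n .
\]
Then $J$ is generated by elements whose linear parts form a basis of the annihilator of $\ker TF$. Moreover, $J+\mm^q=J_n+\mm^q$ whenever $2^n\ge q$.
\end{lemma}
\begin{proof}
Write $\OO_X=k\{x,y\}/I$ with $I\subseteq(x,y)^2$, where the tuples $x,y$ are chosen so that $\ker TF=\{y=0\}$ and $\im TF=\{x=0\}$. Then $F$ is induced by a convergent map
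\[
\widetilde F(x,y)=\bigl(P(x,y),\,By+Q(x,y)\bigr),
\]
where $B$ is an invertible matrix and $P,Q$ have order at least two. The graph of a tuple $\psi(x)$ of order at least two is invariant under $\widetilde F$ exactly when $\psi$ is a fixed point of
\[
\Gamma\psi=B^{-1}\bigl(\psi(P(x,\psi))-Q(x,\psi)\bigr).
\]
The operator $\Gamma$ preserves the set of formal tuples of order at least two. If $\psi\equiv\psi'$ modulo $(x)^n$ with $n\ge2$, then $\Gamma\psi\equiv\Gamma\psi'$ modulo $(x)^{n+1}$. Thus each coefficient of $\Gamma^n(0)$ is eventually constant, and the limit $\psi$ is a formal fixed point.

To see that $\psi$ converges, choose $C\ge1$ that bounds the sum of the absolute values of the entries of $B^{-1}$ and satisfies $\|P\|_\rho,\|Q\|_\rho\le C\rho^2$ for all small $\rho$. Fix such a $\rho$ with $2C^2\rho\le1$. If $\chi$ has order at least two and $\|\chi\|_\rho\le\rho$, then \eqref{eq:subst} gives $\|Q(x,\chi)\|_\rho\le C\rho^2$ and
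\[
\|\chi(P(x,\chi))\|_\rho\le\|\chi\|_{C\rho^2}\le C\rho\,\|\chi\|_\rho\le C\rho^2 .
\]
Hence $\|\Gamma\chi\|_\rho\le2C^2\rho^2\le\rho$. It follows that $\|\Gamma^n(0)\|_\rho\le\rho$ for all $n$, and so $\|\psi\|_\rho\le\rho$.

Put $g=y-\psi(x)$, so that $(x,g)$ is a system of coordinates. As $\psi$ is a fixed point, $g\circ\widetilde F$ vanishes for $g=0$. Thus $g\circ\widetilde F=Mg$ for a matrix $M$ over $k\{x,y\}$, which is invertible because $M(0)=B$. The ideal $J'=(g)\OO_X$ therefore satisfies $F^*(J')\OO_X=J'$, whence $J'\subseteq J_n$ for all $n$. On the other hand, $F^*(\mm)\subseteq J'+\mm^2$, because $F^*x=P$. By induction,
\[
J'\subseteq J_n\subseteq J'+\mm^{2^n}.
\]
Krull's intersection theorem gives $J=J'$, and both assertions follow.
\end{proof}

We call the subgerm $K(F)\subseteq X$ defined by $J$ the \emph{stable subgerm} of $F$. Its tangent space is $\ker TF$. If $F'$ is such an endomorphism of $X'$ and $h\colon X\to X'$ satisfies $hF=F'h$, then $h^*$ carries each ideal $J_n$ of $F'$ into the corresponding ideal of $F$. Thus $h$ maps $K(F)$ to $K(F')$. Consequently, for an endomorphism $F$ of a diagram with $TX=\ker TF\oplus\im TF$, the stable subgerms form a subdiagram $K(F)$.

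The following result plays the role of the telescope splitting in \cite[proposition 2.1]{FP}. The step of the proof that takes place in a finite-dimensional algebra is close to \cite[proposition 3.6]{Sakurai}.

\begin{proposition}\label{prop:lift}
Let $X$ be a diagram, and let $\mu$ realize an idempotent $e\in N(X)$. Put $F(x)=\mu(x,0)$ and $G(x)=\mu(0,x)$. Then $\mu$ restricts to an isomorphism
\[
\varphi\colon K(G)\times K(F)\longrightarrow X,
\]
which induces the decomposition $TX=\im e\oplus\ker e$.
\end{proposition}
\begin{proof}
Since $TF=e$ and $TG=1-e$, the subdiagrams $K(G)$ and $K(F)$ are defined and have tangent spaces $\im e$ and $\ker e$. Moreover $T\varphi(u,v)=u+v$. It remains to check that $\varphi$ is an isomorphism at each object, so we may assume that $X$ is a germ. As $T\varphi$ is bijective, $\varphi^*$ is surjective.

Fix $q\ge2$ and put $R=\OO_X/\mm^q$. Let $\pi_F\colon R\to R_F$ and $\pi_G\colon R\to R_G$ be the Fitting projections of $F^*$ and $G^*$, viewed as retractions onto subalgebras. On $\mm/\mm^2$ the Fitting projections induce the transposed idempotents $e^*$ and $1-e^*$. Hence the inclusions identify the cotangent spaces of the retracts $R_F$ and $R_G$ with $\im e^*$ and $\im(1-e^*)$.

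Let $S$ be the quotient of $R_F\otimes_kR_G$ by the $q$-th power of its maximal ideal. Consider the homomorphisms
\[
S\xrightarrow{\ \text{multiplication}\ }R
\qquad\text{and}\qquad
R\xrightarrow{\ (\pi_F\otimes\pi_G)\mu^*\ }S .
\]
On cotangent spaces they are $(\ell,\ell')\mapsto\ell+\ell'$ and $\ell\mapsto(e^*\ell,(1-e^*)\ell)$, so both are surjective. Since $R$ and $S$ are finite-dimensional, both are bijective.

For large $n$ the maximal ideal $\mm_F$ of $R_F$ is the image of $(F^n)^*(\mm)$ in $R$. By lemma~\ref{lem:stable} and the multiplication isomorphism,
\[
\OO_{K(F)}/\mm^q=R/\mm_FR\cong S/\mm_FS\cong R_G .
\]
In the same way $\OO_{K(G)}/\mm^q\cong R_F$. Therefore $\OO_{K(G)\times K(F)}/\mm^q\cong S$ has the same dimension as $R$, and the surjection $\varphi^*$ is bijective modulo $\mm^q$. This holds for every $q$, so $\ker\varphi^*\subseteq\bigcap_q\mm^q=0$.
\end{proof}

\begin{definition}
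A non-trivial diagram $X$ is \emph{indecomposable} if it is not isomorphic to a product of two non-trivial diagrams. It is \emph{strongly indecomposable} if every element of $N(X)$ is nilpotent or invertible.
\end{definition}

Propositions \ref{prop:normal}(ii) and \ref{prop:lift} show that indecomposability can be read off from $N(X)$.

\begin{proposition}\label{prop:detect}
A non-trivial diagram $X$ is indecomposable if and only if $N(X)$ has no idempotents other than $0$ and $1$. In particular, strongly indecomposable diagrams are indecomposable. \qed
\end{proposition}

Although $N(X)$ need not be closed under addition, for strongly indecomposable $X$ it has the property of local rings on which the classical exchange argument depends.

\begin{lemma}\label{lem:local}
Let $X$ be strongly indecomposable. If $a_1,\dots,a_m\in N(X)$ have sum $1$, then some $a_i$ is invertible.
\end{lemma}
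\begin{proof}
The non-invertible elements of $N(X)$ form a multiplicative semigroup of nilpotent operators. By Levitzki's theorem \cite[theorem 2.1.7]{RR}, such a semigroup is strictly upper triangular in a suitable basis. No sum of its elements is the identity.
\end{proof}

\begin{theorem}\label{thm:KS}
Suppose that $X_1\times\dots\times X_n\cong Y_1\times\dots\times Y_m$, where all factors are strongly indecomposable diagrams. Then $m=n$ and, after renumbering, $X_i\cong Y_i$ for all $i$.
\end{theorem}
\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Identify both products with a diagram $W$. Let $j,p$ be the inclusion and the projection of $X_1$, and $j_i,p_i$ those of $Y_i$. By proposition~\ref{prop:normal}(ii) and (iii), the elements $a_i=T(pj_ip_ij)$ belong to $N(X_1)$. Their sum is $1$, so by lemma~\ref{lem:local} we may assume that $a_1$ is invertible.

Put $f=p_1j\colon X_1\to Y_1$ and $g=pj_1\colon Y_1\to X_1$. For the same reason as before, $b=T(fg)$ belongs to $N(Y_1)$. It is not nilpotent, since $Tg\,b^l\,Tf=a_1^{l+1}$ for all $l$. Thus both $T(gf)$ and $T(fg)$ are invertible, and $f$ and $g$ are isomorphisms by lemma~\ref{lem:units}.

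Let $X'$ and $Y'$ be the products of the remaining factors. The bijectivity of $Tf$ means that $TW=TX_1\oplus TY'$. Hence the composite $Y'\to W\to X'$ has a bijective tangent map. Likewise, the bijectivity of $Tg$ shows that $X'\to W\to Y'$ has a bijective tangent map. Lemma~\ref{lem:units} gives $X'\cong Y'$, and the induction hypothesis applies.
\end{proof}

\section{Endomorphisms of indecomposable germs and diagrams}\label{sect:strong}

\subsection{Germs}
We use Artin's approximation theorem in its basic form. If $H(x,w)$ is a tuple of convergent series and $\widehat w(x)$ is a formal solution of $H(x,w)=0$ without constant term, then for each $q$ there is a convergent solution congruent to $\widehat w$ modulo $(x)^q$. See \cite{Artin} for characteristic zero and \cite[theorem 1.1]{DL} for arbitrary complete valued fields.

\begin{proposition}\label{prop:artin}
Let $X$ be a germ and $q\ge2$. Every morphism $\widehat X\times\widehat X\to\widehat X$ agrees modulo $\mm^q$ with a morphism $X\times X\to X$. In particular, $N(X)=N(\widehat X)$.
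\end{proposition}
\begin{proof}
Let $\OO_X=k\{x\}/(h_1,\dots,h_l)$. A convergent (respectively formal) morphism is given by a tuple $\mu(x,x')$ without constant term such that
\[
h_i(\mu)=\sum_j u_{ij}\,h_j(x)+\sum_j v_{ij}\,h_j(x'),\qquad i=1,\dots,l,
\]
where $\mu$, $u_{ij}$ and $v_{ij}$ are convergent (respectively formal) series. Every unknown may depend on all the variables $(x,x')$. After translating the $u_{ij}$ and $v_{ij}$ by their constant terms, we can apply Artin's theorem.
\end{proof}

\begin{theorem}\label{thm:strong}
Indecomposable germs are strongly indecomposable. So are indecomposable formal diagrams.
\end{theorem}
\begin{proof}
In both cases $N(X)=N(\widehat X)$. If $a\in N(X)$, then $a^\omega\in N(X)$ by proposition~\ref{prop:normal}(iv). Proposition~\ref{prop:detect} gives $a^\omega=0$ or $a^\omega=1$, so $a$ is nilpotent or invertible.
\end{proof}

We arrive at the solution of the problem left open in \cite{HM}.

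\begin{theorem}\label{thm:main}
Let $X$ be an analytic germ over a complete valued field.
\begin{enumerate}[(i)]
\item $X$ is a finite product of indecomposable germs, and the factors are unique up to order and isomorphism.
\item Given a formal decomposition $\widehat X\cong Y\times Z$ and $q\ge2$, there is an analytic decomposition $X\cong Y'\times Z'$ with $\widehat{Y'}\cong Y$ and $\widehat{Z'}\cong Z$, whose projections, viewed as endomorphisms of $\widehat X$, agree with the given ones modulo $\mm^q$.
\item The indecomposable factors of $\widehat X$ are the completions of those of $X$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Existence follows by induction on $\dim TX$, and uniqueness from theorems \ref{thm:strong} and \ref{thm:KS}.

(ii) Let $\widehat\mu((y,z),(y',z'))=(y,z')$ be the operation on $\widehat X$ given by the decomposition. By proposition~\ref{prop:artin}, it agrees modulo $\mm^q$ with a morphism $\mu\colon X\times X\to X$. Both realize the projection onto $TY$ along $TZ$. Proposition~\ref{prop:lift}, applied to $\mu$, gives $X\cong Y'\times Z'$ with $TY'=TY$ and $TZ'=TZ$ inside $TX$. The composites $\widehat{Y'}\to\widehat X\to Y$ and $Y\to\widehat X\to\widehat{Y'}$ have bijective tangent maps, so $\widehat{Y'}\cong Y$ by lemma~\ref{lem:units}. Similarly $\widehat{Z'}\cong Z$.

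By lemma~\ref{lem:stable}, the ideals of $K(F)$ and $K(G)$ modulo $\mm^q$ depend only on $\mu$ modulo $\mm^q$. The same is then true of $\varphi$, of its inverse, and of the two projections. Applied to $\widehat\mu$, the construction returns $K(G)=Y\times0$, $K(F)=0\times Z$ and the given decomposition. This proves the congruence.

(iii) By (ii) the completion of an indecomposable germ is indecomposable. Now apply (i) to $\widehat X$.
\end{proof}

\subsection{Diagrams}
Proposition~\ref{prop:artin} fails for diagrams (see example~\ref{ex:euler}). In characteristic zero we can avoid it, by showing that a normal endomorphism with an eigenvalue other than $0$ and $1$ produces a linear factor. Here a diagram is \emph{linear} if it consists of germs of vector spaces at the origin and linear maps. The next lemma is a natural version of the classical splitting of a germ along non-vanishing vector fields (cf.\ \cite{Rossi}).

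\begin{lemma}\label{lem:linear}
Let $\operatorname{char}k=0$. Let $X$ be a diagram and $\nu\colon X\times X\to X$ a morphism with $\nu(0,y)=y$, and write $T\nu(u,v)=bu+v$. Then the linear diagram $L=\im b^\omega$ is a direct factor of $X$.
\end{lemma}
\begin{proof}
Since $b$ is the tangent map of the endomorphism $x\mapsto\nu(x,0)$, the spaces $L_d\subseteq TX_d$ do form a linear diagram. Let $F$ be a high iterate of this endomorphism. Then $\im TF=L$ and $\ker TF=\ker b^\omega$, so $K=K(F)$ is defined. We will show that $X\cong L\times K$.

For $v\in L_d$ and $h\in\OO_{X_d}$, let $\xi_v(h)\in\OO_{X_d}$ be the derivative of $h(\nu(x,y))$ with respect to $x$, at $x=0$ and in the direction $v$. Since $\nu(0,y)=y$, this defines a derivation $\xi_v$. It depends linearly on $v$, and its value at the origin is $bv$. For every structure map $\gamma\colon X_d\to X_{d'}$, the naturality of $\nu$ gives
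\begin{equation}\label{eq:natural}
\xi_v\circ\gamma^*=\gamma^*\circ\xi_{T\gamma(v)} .
\end{equation}
Choose a basis $v_i$ of $L_d$ with dual coordinates $t_i$, put $\xi_t=\sum t_i\xi_{v_i}$, and define a homomorphism
\[
\alpha_d^*\colon\OO_{X_d}\to\widehat{\OO}_{X_d}[[t]],\qquad h\mapsto\sum_{n\ge0}\frac{\xi_t^n(h)}{n!}.
\]

This homomorphism takes the coordinates $z_j$ of $X_d$ to convergent series. Indeed, lift the $\xi_{v_i}$ to convergent vector fields on the ambient space. Over $\RR$ and $\CC$ we obtain the Taylor series of the time-one flow of $\xi_t$, which is analytic in $(t,z)$ near the origin. In all other cases the absolute value is non-archimedean. Then $\|\partial h/\partial z_j\|_\rho\le\rho^{-1}\|h\|_\rho$, so the lifted fields are bounded operators for small $\rho$, while $|1/n!|$ grows at most geometrically. This gives convergence for small $t$.

By \eqref{eq:natural} we have thus defined a morphism of diagrams $\alpha\colon L\times X\to X$, with $T\alpha(t,v)=bt+v$. As $b$ is invertible on $L$, the restriction $L\times K\to X$ has a bijective tangent map. By lemma~\ref{lem:units} it suffices to find, for each $d$ separately, a morphism of germs $X_d\to L_d\times K_d$ with a bijective tangent map.

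By lemma~\ref{lem:stable}, $K_d$ is the fibre over $0$ of a morphism $g\colon X_d\to L_d$ with $Tg=b^\omega$. The endomorphism $\theta(t,x)=(g(\alpha_d(t,x)),x)$ of $L_d\times X_d$ has tangent map $(t,v)\mapsto(bt+b^\omega v,v)$, so it is an automorphism. Put $r(x)=\alpha_d(\theta^{-1}(0,x))$. Then $gr=0$, so $r$ factors through $K_d$, and $Tr=1-b^\omega$. The morphism $(g,r)$ is the one we need.
\end{proof}

\begin{theorem}\label{thm:diagrams}
Let $\operatorname{char}k=0$. Then indecomposable diagrams are strongly indecomposable. Consequently, every diagram is a finite product of indecomposable diagrams, and the factors are unique up to order and isomorphism.
\end{theorem}
\begin{proof}
Let $X$ be indecomposable and $a\in N(X)$. Since $1/2$ is not a root of unity, each eigenvalue $\lambda$ of $a$ in an algebraic closure of $k$ satisfies $\lambda^n=1/2$ for at most one $n\ge1$. So there is a power $c=a^n\in N(X)$ such that $2c-1$ is invertible. It suffices to show that $c$ is nilpotent or invertible.

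Suppose first that $c(1-c)$ is nilpotent. For $l=\dim TX$ we then have $c^\omega=1-(1-c^l)^l$. This element is normal by proposition~\ref{prop:normal}(i), hence equal to $0$ or $1$ by proposition~\ref{prop:detect}.

Now suppose that $c(1-c)$ is not nilpotent. Let $\mu$ realize $c$, and put $\sigma(x,y)=(\mu(x,y),\mu(y,x))$. Then
\[
T\sigma=\begin{pmatrix}c&1-c\\1-c&c\end{pmatrix}
\quad\text{has the inverse}\quad
(2c-1)^{-1}\begin{pmatrix}c&c-1\\c-1&c\end{pmatrix},
\]
so $\sigma$ is an automorphism of $X\times X$. With $p_1$ the first projection, define
\[
\nu(x,y)=p_1\sigma^{-1}\bigl(\mu(y,x),\,\mu(0,y)\bigr).
\]
We have $\nu(0,y)=p_1\sigma^{-1}\sigma(y,0)=y$ and $T\nu(u,v)=bu+v$, where $b=(2c-1)^{-1}c(1-c)$ is not nilpotent. By lemma~\ref{lem:linear}, $X$ has a non-trivial linear factor. Being indecomposable, $X$ is isomorphic to a linear diagram, and hence to the diagram $d\mapsto TX_d$. The map $c$ is an endomorphism of the latter, which therefore splits as $\im c^\omega\times\ker c^\omega$. Again $c^\omega$ is $0$ or $1$.

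Decompositions exist by induction on $\dim TX$, and they are unique by theorem~\ref{thm:KS}.
\end{proof}

Theorem~\ref{thm:diagrams} applies to each of the structures in example~\ref{ex:diagrams}. For instance, let $f,g,h$ be germs of real or complex analytic self-maps at fixed points. If $f\times h$ is analytically conjugate to $g\times h$, or $f\times f$ to $g\times g$, then $f$ is analytically conjugate to $g$. No hypothesis on resonances or small divisors is involved. The same holds for left-right equivalence of arbitrary analytic map germs.

We finish with two self-maps of the plane germ. In both, the linear part is diagonal with distinct eigenvalues. The factors of a non-trivial decomposition would be reduced and of embedding dimension one, so they would be transverse invariant smooth curves. One of them would be tangent to the $x$-axis, and thus be the graph of a convergent series $\psi(x)$.

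\begin{example}\label{ex:euler}
Parts (ii) and (iii) of theorem~\ref{thm:main} do not extend to diagrams. Over $\CC$ consider the following discrete variant of Euler's equation:
\[
f(x,y)=\Bigl(\frac{x}{1+x},\ 2y+x^2\Bigr).
\]
The graph of $\psi$ is invariant if and only if $\psi(x/(1+x))=2\psi(x)+x^2$. There is a unique formal solution, and in the coordinates $(x,y-\psi(x))$ the map $f$ is the product of $x\mapsto x/(1+x)$ and $y\mapsto2y$. If $\psi$ were convergent, iteration of the equation would give
\[
\psi(1/z)=-\sum_{n\ge0}2^{-n-1}(z+n)^{-2}
\]
for large $\operatorname{Re}z$. The left side is holomorphic outside a disc, whereas the right side has poles at all negative integers, a contradiction. Thus $f$ is indecomposable and its completion is not.
\end{example}

\begin{example}
The first assertion of theorem~\ref{thm:diagrams} fails in positive characteristic. Let $k=\mathbb{F}_p((t))$ with the $t$-adic absolute value, and let
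\[
f(x,y)=(tx,\ x^p+y^p).
\]
Since $f$ is additive, the operation $\mu(u,v)=f(u-v)+v$ commutes with $f$. Hence $Tf=\operatorname{diag}(t,0)$ is normal, and it is neither nilpotent nor invertible. An invariant graph satisfies $\psi(tx)=x^p+\psi(x)^p$. The only solution without constant term is
\[
\psi(x)=\sum_{n\ge1}t^{-np^n}x^{p^n},
\]
which diverges. So $f$ is indecomposable but not strongly indecomposable.

By theorems \ref{thm:KS} and \ref{thm:strong}, germs and formal diagrams decompose uniquely in every characteristic. We do not know whether convergent diagrams do so in positive characteristic.
\end{example}

\end{document}
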